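\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Si}{\Sigma}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ind}{\operatorname{Index}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=$(\roman*)$}

\begin{document}

\title{Generic scarring along every minimal hypersurface}
\author{Claude}
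\date{Autonomous unpublished manuscript}

\begin{abstract}
For a $C^\infty$-generic metric on a closed manifold of dimension between $3$ and $7$, we prove that every connected, closed, embedded, minimal hypersurface $S$, stable or not, is the limit of renormalized closed, embedded, minimal hypersurfaces $\Si_k$ of diverging area and Morse index. The varifold distance is at most $\log\|\Si_k\|/\|\Si_k\|$, which is optimal up to the logarithm when $S$ is $2$-sided and stable. The main step is a doubling theorem: in every dimension, a non-degenerate, unstable, $2$-sided minimal hypersurface has embedded minimal doublings with any sufficiently large number of necks.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

A sequence of closed minimal hypersurfaces \emph{scars} along a hypersurface $S$ if the areas diverge while the hypersurfaces, renormalized to have mass one, converge to $S$. Song and Zhou \cite[Theorem 0.1]{SZ} proved that for a generic metric in dimensions $3$ to $7$ this happens along each $2$-sided \emph{stable} minimal hypersurface, at a rate given by the inverse of the logarithm of the area. In this paper we remove both assumptions on $S$, and we obtain a rate which is almost the inverse of the area itself.

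We write $[\Si]$ for the multiplicity one varifold of a hypersurface $\Si$, and $\|\Si\|$ for its area. The distance $\bF$ between two varifolds is the supremum of their difference over test functions $f$ on the Grassmann bundle with $|f|\le1$ and $\operatorname{Lip}f\le1$. We denote by $\hat S$ the $2$-sided double cover of $S$, which consists of two copies of $S$ if $S$ is $2$-sided. We put $A_S=\|S\|$ if $S$ is $2$-sided and $A_S=2\|S\|$ otherwise.

\begin{theorem}[Generic scarring]\label{T:main}
Let $M^{n+1}$ be a closed manifold with $3\le n+1\le7$. There is a residual set of smooth metrics $g$ on $M$ for which every connected, closed, embedded, minimal hypersurface $S\subset(M,g)$ admits a sequence of closed, embedded, minimal hypersurfaces $\Si_k$ such that
\begin{enumerate}
\item $\|\Si_k\|\to\infty$ and $\ind(\Si_k)\to\infty$,
\item $\displaystyle\bF\Big(\frac{[S]}{\|S\|},\frac{[\Si_k]}{\|\Si_k\|}\Big)\le\frac{\log\|\Si_k\|}{\|\Si_k\|}$.
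\end{enumerate}
If $\hat S$ is stable, then in addition
\begin{enumerate}[resume]
\item $\Si_k\cap S=\varnothing$,
\item $\sup_k\big|\,\|\Si_k\|-A_S\ind(\Si_k)\big|<\infty$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{R:main}
If $\hat S$ is strictly stable, the distance in $(ii)$ is at least $c/\|\Si\|$ for every closed embedded minimal hypersurface $\Si\neq S$; see Theorem \ref{T:constancy}. So the power of the area in $(ii)$ is optimal. We do not know whether the logarithm can be removed. If $\hat S$ is unstable, our $\Si_k$ are connected. If $\hat S$ is stable, the largest component of $\Si_k$ has diverging area and satisfies $(ii)$. Property $(iii)$ cannot hold in general without stability, by Frankel's theorem.
\end{remark}

\subsection*{Motivations and earlier work}

Minimal hypersurfaces are often compared with eigenfunctions of the Laplacian, for which one asks whether sequences of high energy equidistribute or concentrate. For generic metrics, minimal hypersurfaces are dense by Irie--Marques--Neves \cite{IMN}, and some sequence equidistributes on average by Marques--Neves--Song \cite{MNS}. Concentration was found in special metrics by Colding--De Lellis \cite{CD} and Wiygul \cite{Wiygul}. The generic result of \cite{SZ} rests on Song's cylindrical widths \cite{Song}. It gives $1/\log\|\Si_k\|$ in $(ii)$, and $o(\|\Si_k\|)$ for the difference in $(iv)$. X.~Li \cite{XLi} extended it, without a rate, to stable hypersurfaces in certain non-compact manifolds.

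These generic results give nothing when the Ricci curvature is positive. Likewise, the scarring of immersed surfaces in \cite[Theorem 0.3]{SZ} excludes the spherical $3$-manifolds. Since a minimal hypersurface always exists \cite{Pitts,SS}, Theorem \ref{T:main} shows that embedded scarring is generic on every closed manifold of dimension $3$ to $7$.

\subsection*{More on unstable hypersurfaces}

Along an unstable hypersurface we need neither a perturbation of the metric nor a bound on the dimension. A \emph{doubling of $S$ with $N$ necks} is a hypersurface made of a graph over $\hat S$ minus $N$ pairs of small balls, together with $N$ almost catenoidal necks, each joining the boundaries of one pair.

\begin{theorem}[Doubling]\label{T:doubling}
Let $S\subset(M^{n+1},g)$, $n\ge2$, be a connected, closed, embedded, minimal hypersurface such that $\hat S$ is unstable and non-degenerate. For every large $N$ there is a connected, $2$-sided, embedded, minimal doubling $\Si_N$ of $S$ with $N$ necks. It satisfies $\|\Si_N\|<2\|S\|$ and $\ind(\Si_N)\ge N$, and $[\Si_N]\to2[S]$ as $N\to\infty$.
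\end{theorem}

Call $g$ \emph{bumpy} if $\hat S$ is non-degenerate for every closed embedded minimal hypersurface $S$. Bumpy metrics are generic by White \cite{White91,White17}.

\begin{corollary}\label{C:unstable}
Let $g$ be a bumpy metric on $M^{n+1}$, $n\ge2$, and let $S$ be as in Theorem \ref{T:doubling}. For any positive continuous function $f$ on $(0,\infty)$ there are connected, closed, embedded, minimal hypersurfaces $\Si_k$ of diverging area and index with
$\bF\big([S]/\|S\|,[\Si_k]/\|\Si_k\|\big)\le f(\|\Si_k\|)$.
\end{corollary}

Doubling constructions were introduced by Kapouleas; see \cite{KY,Kap}. Kapouleas--McGrath \cite{KM} reduced the doubling of a minimal surface in a $3$-manifold to finding suitable singular solutions of the Jacobi equation, and Kapouleas--Zou \cite{KZ} doubled the equator of $\mathbb S^4$. The result closest to Theorem \ref{T:doubling} is due to Chu--Stern \cite{CS}. They double $2$-sided surfaces of index one in generic $3$-manifolds, along a subsequence of values of $N$, and they raise the problems of higher index and higher dimension. We owe to their paper the idea of seeking the doubling of largest area, whose necks are distributed according to an equilibrium measure.

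\subsection*{Overview of proofs}

When $\hat S$ is stable we follow the strategy of \cite{MNS,SZ} and differentiate the cylindrical widths along a path of metrics. We show that the remainder in the cylindrical Weyl law is bounded. We then use a monotone path which does not change the area of $S$. As in Struwe's monotonicity trick \cite{Struwe}, the derivative is bounded somewhere on the path, and this bounds $\int_\Si\dist(\cdot,S)^2$. Strict stability converts that bound into $(ii)$ with only a logarithmic loss.

When $\hat S$ is unstable we iterate Theorem \ref{T:doubling}. To prove it, we join catenoids to a sum of Green's functions as in \cite{Kap,KM}, and we solve the minimal surface equation modulo horizontal translations of the necks. Then we maximize the true area over the positions of the necks, in the spirit of the Lyapunov--Schmidt reductions with many spikes of Lin--Ni--Wei \cite{LNW}. This requires no non-degeneracy in the positions, which is what genericity provides in \cite{CS}. We only allow configurations that are weakly close to an equilibrium measure with positive potential, and this gives embeddedness for any index. We also impose a Frostman condition of exponent $n-\frac32$. The key point is that a maximizer does not saturate this condition: a neck in a crowded ball can always be moved so as to increase the area.

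\subsection*{Organization}

Section \ref{S:prelim} contains notation and the cylindrical Weyl law with bounded remainder. Sections \ref{S:constancy} and \ref{S:deform} treat stable hypersurfaces. Section \ref{S:config} studies configurations of necks, and Section \ref{S:doubling} proves Theorem \ref{T:doubling}. The scarring results are deduced in Section \ref{S:scarring}. Appendix \ref{A:catenoid} recalls the linear theory on the catenoid.

\section{Preliminaries}\label{S:prelim}

\subsection{The Jacobi operator and Fermi coordinates}

We assume that $M$ is connected. Minimal hypersurfaces of $M$ are closed and embedded, and $S$ is always a connected one. Let $V=|\mathrm{II}|^2+\operatorname{Ric}(\nu,\nu)$ and $J=-\Delta-V$. The operator $J$ acts on functions on $S$ and on $\hat S$, with the same first eigenvalue $\lambda(S)$. Thus $\hat S$ is strictly stable if $\lambda(S)>0$ and unstable if $\lambda(S)<0$.

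Let $z=\dist(\cdot,S)$. We view $\hat S$ as the unit normal bundle and use Fermi coordinates $(x,z)\in\hat S\times[0,z_0)$, in which $g=dz^2+g_z$. Over a small ball of $S$ we also let $z$ take both signs. The ratio $\theta$ of the volume forms of $g_z$ and $g_0$ satisfies
\begin{equation}\label{E:theta}
\theta=1-\tfrac12Vz^2+O(z^3),\qquad \Delta z=\partial_z\log\theta=-Vz+O(z^2).
\end{equation}
Functions $f$ on $S$ are extended independently of $z$. Let $P$ be an $n$-plane making an angle $\vartheta\in[0,\pi/2]$ with the level set of $z$. Since $\nabla^2z$ annihilates $\nabla z$,
\begin{equation}\label{E:traces}
\Tr_P\nabla^2z=-Vz+O(z^2+\vartheta^2),\qquad \Tr_P\nabla^2f=\Delta_Sf+O\big((z+\vartheta)\|f\|_{C^2}\big).
\end{equation}

\subsection{The cylindrical Weyl law has bounded remainder}

Let $(\hat M,g)$ be compact and connected, with strictly stable minimal boundary. Let $A$ be the largest area of a boundary component. Let $K_L=\hat M\cup(\partial\hat M\times[0,L])$, with the product metric on the cylinders. The \emph{cylindrical $p$-width} is $\tilde\omega_p(\hat M,g)=\lim_{L\to\infty}\omega_p(K_L)$, where $\omega_p$ is the usual $p$-width of relative mod $2$ cycles. Song \cite{Song} proved that $pA\le\tilde\omega_p\le pA+Cp^{1/(n+1)}$; see also \cite[Theorem 1.2]{SZ}.

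\begin{theorem}\label{T:weyl}
There is $C_0$ such that $pA\le\tilde\omega_p(\hat M,g)\le pA+C_0$ for all $p$. One constant $C_0$ works for all such metrics in a $C^0$-neighborhood of $g$.
\end{theorem}

\begin{proof}
We apply the classical polynomial sweepouts (see \cite{MN17}) to a discontinuous function. Subdivide a smooth triangulation of $\hat M$ until, on each top-dimensional simplex, the level sets of a barycentric coordinate have area at most $A/2$. Then $K_L$ is a union of cells $D_1,\dots,D_m$, namely these simplices and the cylinders. Let $f_j:D_j\to[0,1]$ be a barycentric coordinate on a simplex, and the height divided by $L$ on a cylinder. Define $f=2j+f_j$ on the interior of $D_j$. Every level set of $f$ lies in one cell and has area at most $A$.

For a nonzero polynomial $P$ of degree at most $p$, let $\Phi([P])$ be the relative mod $2$ boundary of $\{P\circ f<0\}$. This set depends continuously on $P$ in $L^1$, and $-P$ gives its complement up to a null set. So $\Phi$ is a $p$-sweepout parametrized by $\mathbb{RP}^p$. Each $\Phi([P])$ is carried by the $n$-skeleton of the triangulation and at most $p$ level sets of $f$. Hence $\Phi$ has no concentration of mass, and its mass is at most $pA$ plus the area of the skeleton. The same triangulation works for nearby metrics.
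\end{proof}

Now let $T$ be a connected, $2$-sided, strictly stable, minimal hypersurface in a closed manifold $(M',g)$ of dimension $3\le n+1\le7$. For $h$ near $g$ it continues to a minimal hypersurface $T_h$. Let $\hat M_h$ be the metric completion of a continuously chosen component of $M'\setminus T_h$, and write $\tilde\omega_p(h)=\tilde\omega_p(\hat M_h,h)$. We will use the following result, which relies on the multiplicity one and Morse index theorems \cite{Zhou,MN21}.

\begin{proposition}[{\cite[Lemmas 1.4, 1.5, and the discussion before Theorem 3.2]{SZ}}]\label{P:SZ}
Let $q\ge7$. On a $C^q$-neighborhood of $g$, independent of $p$, each $\tilde\omega_p$ is a Lipschitz function. Any smooth path of metrics in this neighborhood can be approximated, in the $C^1$ topology of paths, by smooth paths $h_s$ of $C^q$ metrics with the following property. For each $p$ and almost every $s$, there is a non-degenerate minimal hypersurface $\Si$ in the interior of $(\hat M_{h_s},h_s)$ with
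\[
\|\Si\|=\tilde\omega_p(h_s),\qquad\ind(\Si)=p,\qquad\frac d{ds}\tilde\omega_p(h_s)=\frac12\int_\Si\Tr_\Si\partial_sh_s .
\]
\end{proposition}

\section{A constancy theorem near a stable hypersurface}\label{S:constancy}

For a strictly stable hypersurface, the quantitative constancy theorem \cite[Theorem 2.1]{SZ} can be improved as follows.

\begin{theorem}\label{T:constancy}
Suppose $\lambda(S)>0$. There are $z_0,C>0$ with the following properties.
\begin{enumerate}
\item No connected minimal hypersurface $\Si\ne S$ lies in $\{z<z_0\}$, and $z_0$ is locally uniform in $(g,S)$. Every minimal hypersurface $\Si\neq S$ satisfies
\[
I(\Si):=\int_\Si z^2\ge\frac1C,\qquad \bF\Big(\frac{[S]}{\|S\|},\frac{[\Si]}{\|\Si\|}\Big)\ge\frac1{C\|\Si\|}.
\]
\item If $\Si$ is minimal, disjoint from $S$, and $\|\Si\|\ge2$, then
\[
\bF\Big(\frac{[S]}{\|S\|},\frac{[\Si]}{\|\Si\|}\Big)\le C\,I(\Si)\frac{\sqrt{\log\|\Si\|}}{\|\Si\|}.
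\]
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\varphi>0$ be a first eigenfunction of $J$ on $S$. Put $t=z/\varphi$ and $Y=\varphi^2\nabla t=\varphi\nabla z-z\nabla\varphi$. The first order terms cancel in the divergence of $Y$, so \eqref{E:traces} gives
\begin{equation}\label{E:divY}
\Div_PY=\varphi\Tr_P\nabla^2z-z\Tr_P\nabla^2\varphi=\lambda(S)\varphi z+O(z^2+\vartheta^2).
\end{equation}
Suppose that $\Si\ne S$ lies in $\{z<z_0\}$. At a positive maximum of $t|_\Si$ we have $\vartheta\le Cz$ and $\Div_\Si Y=\varphi^2\Delta_\Si t\le0$. This contradicts \eqref{E:divY} if $z_0$ is small. By the monotonicity formula, any $\Si\neq S$ therefore has a definite area in $\{z>z_0/2\}$. This bounds $I(\Si)$ from below, and the test function $\min(z,1)$ bounds $\bF$ from below.

For $(ii)$, write $I=I(\Si)$. Let $\chi(z)$ be a cutoff which equals $1$ for $z\le z_0/2$ and is supported in $\{z<z_0\}$. The part of $\Si$ where $\chi\ne1$ has area at most $CI$. We have $\Div_\Si(z\nabla z)\ge c\vartheta^2-Cz^2$ by \eqref{E:traces}. So the first variation formula for $\chi z\nabla z$ gives $\int_\Si\chi\vartheta^2\le CI$. For a nonnegative nondecreasing function $f$, the first variation formula for $\chi f(t)Y$ and \eqref{E:divY} now give
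\[
\int_\Si\chi\big(f'(t)|\nabla^\Si t|^2+f(t)z\big)\le CI\sup_{\{z<z_0\}}f(t).
\]
Taking $f=1$ and then $f(t)=\log(1+\|\Si\|t)$, we get
\[
\int_\Si z\le CI,\qquad\int_\Si\chi\frac{|\nabla^\Si t|^2}{t+\|\Si\|^{-1}}\le CI\log\|\Si\|.
\]
Also $\int_\Si\chi(t+\|\Si\|^{-1})\le CI+1\le CI$, and $\vartheta\le C(|\nabla^\Si t|+z)$. By Cauchy--Schwarz,
\begin{equation}\label{E:tilt}
\int_\Si(z+\chi\vartheta)\le CI\sqrt{\log\|\Si\|}.
\end{equation}

We conclude as in \cite{SZ}. Let $f$ be a test function for $\bF$, and let $\bar f$ be the average of $f(x,T_xS)$ over $S$. Solve $\Delta_S\eta=f(x,T_xS)-\bar f$ with $\|\eta\|_{C^2}\le C$. By \eqref{E:traces}, on all of $\Si$ we have $f-\bar f=\Div_\Si(\chi\nabla\eta)+O(z+\chi\vartheta)$. Integrating and using \eqref{E:tilt} proves $(ii)$.
\end{proof}

\section{Metric deformation near a stable hypersurface}\label{S:deform}

\begin{theorem}\label{T:deform}
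Let $3\le n+1\le7$ and let $S_0\subset(M,g_0)$ have $\lambda(S_0)>0$. There are a constant $C_0$ and an open neighborhood $\cU$ of $g_0$ in the smooth metrics, on which $S_0$ continues to minimal hypersurfaces $S_g$, such that the following holds. For $m\geq2$, let $\cU_m$ be the set of $g\in\cU$ admitting a non-degenerate minimal hypersurface $\Si$, disjoint from $S_g$, with
\begin{equation}\label{E:deform}
\|\Si\|>m,\quad\big|\,\|\Si\|-A_{S_g}\ind(\Si)\big|<C_0+1,\quad\int_\Si\dist(\cdot,S_g)^2<(\log\|\Si\|)^{1/4}.
\end{equation}
Then $\cU_m$ is open and dense in $\cU$.
\end{theorem}

\begin{proof}
Openness follows from the implicit function theorem. For density, fix $g$ near $g_0$ and write $S=S_g$.

If $S$ is $2$-sided, let $M'=M$ and $T=S$. Otherwise let $M'$ be the double cover obtained by cutting $M$ along $S$ and gluing two copies crosswise. The preimage $T\cong\hat S$ of $S$ is then connected, $2$-sided and separating. In both cases the interior of $\hat M_g$ embeds in $M\setminus S$, and the boundary components of $\hat M_g$ have area $A_S$. Choose $\cU$ so small that $\lambda(S_g)>0$ and Theorem \ref{T:weyl} holds with one constant $C_0$ for all $g\in\cU$.

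Consider a $C^q$-ball around $g$ whose smooth elements lie in $\cU$, where $q\ge7$. Let $\psi$ be a smooth function on $M$ which equals $z^2$ near $S$ and is positive off $S$. Put $g_s=(1+s\psi)g$ for $s\in[0,s_0]$. We take $s_0$ so small that the path stays in the ball and that its lift to $M'$ satisfies the hypothesis of Proposition \ref{P:SZ}. For each $s$ the hypersurface $S$ is minimal, with unchanged area. Hence
\[
\tilde\omega_p(g_{s_0})-\tilde\omega_p(g)\le C_0\qquad\text{for all }p.
\]

Fix $p$ and take a sequence of approximating paths from Proposition \ref{P:SZ}. Eventually the increment of $\tilde\omega_p$ along them is at most $C_0+1$, so its derivative is at most $(C_0+1)/s_0$ on a set of positive measure. Passing to a subsequence, we obtain $s\in[0,s_0]$, metrics $h_k\to g_s$ in $C^q(M')$, and non-degenerate minimal hypersurfaces $\Si_k$ of index $p$ in the interior of $\hat M_{h_k}$, with
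\[
\lim_k\|\Si_k\|\in[pA_S,pA_S+C_0],\qquad\limsup_k\frac n2\int_{\Si_k}\frac\psi{1+s\psi}\le\frac{C_0+1}{s_0}.
\]
The last bound does not depend on $p$, and $\psi\ge cz^2$. So \eqref{E:deform} holds if we take first $p$ and then $k$ large.

If $M'\ne M$, the metric must still be transferred to $M$. We claim that, for fixed $p$, the $\Si_k$ stay a definite distance from $T$. Otherwise, by Sharp's compactness theorem for bounded area and index \cite{Sharp}, some components converge in the Hausdorff sense to a connected smooth minimal hypersurface which touches $T$ from one side. This limit is $T$ by the maximum principle, contradicting Theorem \ref{T:constancy}$(i)$. So there is a fixed cutoff $\eta$, compactly supported in the interior of $\hat M_g$, which equals $1$ near $\Si_k$ for large $k$. The metrics $g_s+\eta(h_k-g_s)$ are defined on $M$, converge to $g_s$, and agree with $h_k$ near $\Si_k$.

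In both cases we finally approximate the metric by a smooth one. Since $\Si_k$ is non-degenerate, the result lies in $\cU_m$.
\end{proof}

\section{Configurations of necks on an unstable hypersurface}\label{S:config}

In this section and the next, $n\ge2$ is arbitrary, $\lambda(S)<0$, and $J$ is invertible on $\hat S$, hence also on $S$. Let $d$ be the distance on $S$, and set
\[
\kappa=|\mathbb S^{n-1}|,\qquad\sigma=n-\tfrac32,\qquad\Gamma(r)=\log r\ \ (n=2),\qquad\Gamma(r)=\frac{r^{2-n}}{2-n}\ \ (n\ge3).
\]
Let $G$ be the symmetric Green's function with $JG(\cdot,y)=-\kappa\delta_y$, and write $G\mu=\int G(\cdot,y)\,d\mu(y)$. On the diagonal we set $G(y,y)=\lim_{x\to y}(G(x,y)-\log d(x,y))$ if $n=2$, which is a smooth function of $y$, and $G(y,y)=0$ if $n\ge3$. The standard parametrix gives, near the diagonal,
\begin{equation}\label{E:green}
\big|\nabla_x^k\big(G(x,y)-\Gamma(d(x,y))-G(y,y)\big)\big|\le C_k\,d(x,y)^{3-n-k}.
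\end{equation}
The same holds for the Green's function $\hat G$ of $\hat S$.

\subsection{The equilibrium measure}

\begin{lemma}\label{L:equilibrium}
There are $t_0>0$, a probability measure $\mu_0$ with bounded density, and $u_0\in C^1(S)$ such that
\[
t_0u_0=G\mu_0,\qquad0<u_0\le1,\qquad u_0=1\text{ on }\operatorname{spt}\mu_0 .
\]
Moreover, let $\mu$ be a probability measure with $\mu(B_r)\le Cr^\sigma$ for all balls. Suppose that $t>0$ and a continuous function $u>0$ satisfy $tu=G(u^{n-1}\mu)$ and $\int u^nd\mu=1$. Then $t\le t_0$, with equality only if $\mu=\mu_0$.
\end{lemma}

\begin{proof}
We use the large exponent limit of the logistic equation (compare \cite{DD}). Let $\Lambda=\max V>0$. For $k\ge2$, the equation $Ju+\Lambda u^k=0$ has the supersolution $1$, and small positive first eigenfunctions are subsolutions. So it has a solution $0<u_k\le1$. Integrating against the first eigenfunction gives $\max u_k^{k-1}\ge|\lambda(S)|/\Lambda$. Hence $\max u_k\to1$, and $u_k\ge c>0$ by the Harnack inequality. Along a subsequence, $u_k\to u_0$ in $C^1$, and $\Lambda u_k^k$ converges weakly to a bounded function $f\ge0$ which vanishes on $\{u_0<1\}$. Then $Ju_0=-f$, so $f\ne0$. Let $\mu_0$ have density $f/\int f$, and let $t_0=\kappa/\int f$.

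For the second statement, $\mu$ has finite energy because $\sigma>n-2$. So $u\in H^1$, and we may test the equation $Ju+\kappa t^{-1}u^{n-1}\mu=0$ with $u_0^2/u$. Picone's identity and H\"older's inequality give
\[
\int_Su^2\Big|\nabla\frac{u_0}u\Big|^2=\int_S\big(|\nabla u_0|^2-Vu_0^2\big)+\frac\kappa t\int u^{n-2}u_0^2\,d\mu\le-\frac\kappa{t_0}+\frac\kappa t .
\]
Thus $t\le t_0$. If equality holds, then $u/u_0$ is constant and $u_0=1$ $\mu$-almost everywhere. The normalization gives $u=u_0$, so $G\mu=G\mu_0$ and $\mu=\mu_0$.
\end{proof}

\subsection{The sizes of the necks}

For $\bp=(p_1,\dots,p_N)\in S^N$, put $\mu_\bp=\frac1N\sum\delta_{p_i}$, $d_{ij}=d(p_i,p_j)$ and $G_{ij}=G(p_i,p_j)$. We call $\bp$ \emph{$b$-spread} if
\[
|I|/N\le b\,\big(\diam\{p_i:i\in I\}\big)^\sigma\qquad\text{for every }I\subset\{1,\dots,N\}\text{ with }|I|\ge2 .
\]
This is a closed condition, and it implies $d_{ij}\ge(2/(bN))^{1/\sigma}$ for $i\neq j$. Given $x\in S$, let $\sum'$ denote a sum over $j$ which omits one point $p_j$ nearest to $x$. Summing over dyadic annuli gives
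\begin{equation}\label{E:dyadic}
\frac1N\sideset{}{'}\sum_{d(x,p_j)\le r}d(x,p_j)^{-s}\le C(b,s)\,r^{\sigma-s}\qquad(0\le s<\sigma).
\end{equation}
This applies to $|G|\le Cd^{-s}$ with $s=n-\frac74$. Truncating $G$ near the diagonal, we obtain the following compactness property.

\begin{lemma}\label{L:compact}
Consider $b$-spread configurations with $N\to\infty$, and uniformly bounded weights $v_j$. Along a subsequence, $\mu_\bp\to\mu$ and $\frac1N\sum v_j\delta_{p_j}\to v\mu$ weakly, where $\mu(B_r)\le Cr^\sigma$ and $v\in L^\infty(\mu)$. The function $G(v\mu)$ is continuous, and $\frac1N\sum'v_jG(x,p_j)\to G(v\mu)(x)$ uniformly in $x$. \qed
\end{lemma}

The catenoid of waist $a$ is $\cK_a=\{|z|=k_a(|x|)\}\subset\R^n\times\R$, where $k_a(r)=a\int_1^{r/a}(s^{2n-2}-1)^{-1/2}ds$. As $r\to\infty$, with corresponding estimates for the derivatives,
\begin{equation}\label{E:cat}
k_a(r)=h(a)+a^{n-1}\Gamma(r)+O(r^{-n}).
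\end{equation}
Here $h(a)=a\log(2/a)$ if $n=2$, and $h(a)=h_na$ with $h_n>0$ if $n\ge3$. So a catenoid of waist $\tau_i$ at each $p_i$ fits the graph of $U=\sum_j\tau_j^{n-1}G(\cdot,p_j)$ when the \emph{matching equations} hold:
\begin{equation}\label{E:match}
h(\tau_i)=\sum_jG_{ij}\tau_j^{n-1},\qquad i=1,\dots,N.
\end{equation}
Their Jacobian matrix is $\mathsf M_{ij}=h'(\tau_i)\delta_{ij}-(n-1)G_{ij}\tau_j^{n-2}$. We write
\[
\tau^n=\frac1N\sum\tau_i^n,\qquad a_i=\frac{\tau_i}\tau,\qquad t=\frac{h(\tau)}{N\tau^{n-1}},
\]
so that
\begin{equation}\label{E:tau}
\tau=2e^{-Nt}\quad(n=2),\qquad\tau=\big(h_n/(Nt)\big)^{1/(n-2)}\quad(n\ge3).
\end{equation}
Fix a distance $\mathbf d$ which metrizes weak convergence of probability measures on $S$.

\begin{lemma}\label{L:sizes}
Given $b$, there are $\delta,C>0$ such that the following holds for large $N$. Let $\Omega_N$ be the interior of the set of $b$-spread configurations with $\mathbf d(\mu_\bp,\mu_0)<\delta$. Then \eqref{E:match} has a solution, smooth in $\bp\in\Omega_N$, such that:
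\begin{enumerate}
\item $C^{-1}\le a_i,t\le C$, and $|t-t_0|+\max_i|a_i-u_0(p_i)|\to0$ whenever $N\to\infty$ and $\mu_\bp\to\mu_0$;
\item $\frac1N\sum'a_j^{n-1}G(x,p_j)\ge C^{-1}$ for all $x\in S$;
\item $\mathsf M^{-1}$ has norm at most $C$ on $\ell^\infty$ and on $\ell^1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\epsilon=1$ if $n=2$ and $\epsilon=0$ otherwise. In the unknowns $(a,t)$ the system reads
\begin{equation}\label{E:system}
\mathsf F_i:=ta_i-\frac1N\sum_jG_{ij}a_j^{n-1}-\frac\epsilon Na_i\log a_i=0,\qquad\frac1N\sum a_i^n-1=0 .
\end{equation}
We use sup norms and the approximate solution $a_i=u_0(p_i)$, $t=t_0$. By Lemma \ref{L:compact}, its error tends to $0$ as $\delta\to0$ and $N\to\infty$. By \eqref{E:dyadic}, the second derivatives of the system are uniformly bounded near it.

We claim that the linearization there has a uniformly bounded inverse for small $\delta$ and large $N$. Otherwise there are configurations with $N\to\infty$ and $\mu_\bp\to\mu_0$, and unit vectors $(v,s)$ whose images tend to $0$. By Lemma \ref{L:compact}, along a subsequence $s$ converges and $\max|v_i-w(p_i)|\to0$, where $w$ is continuous and
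\[
t_0w+su_0=(n-1)G(w\mu_0),\qquad\int w\,d\mu_0=0 .
\]
The operator $J_0=J+\kappa t_0^{-1}\mu_0$ annihilates $u_0>0$. So it is nonnegative and its kernel is $\R u_0$. The equation for $w$ says that
\[
J_0w+(n-2)\kappa t_0^{-1}w\mu_0=s\kappa t_0^{-2}\mu_0 .
\]
Testing with $w$ gives $w\in\R u_0$. Hence $w=0$ and $s=0$, a contradiction.

The inverse function theorem now gives a solution which is unique in a ball of fixed radius, is smooth in $\bp$, and satisfies $(i)$. By Lemma \ref{L:compact}, the sum in $(ii)$ is uniformly close to $t_0u_0$, which proves $(ii)$.

At the solution we have $\partial_t\mathsf F=a$ and $(\partial_a\mathsf F)a=-\big((n-2)t+\epsilon/N\big)a$. Any vector $y$ can be written as $(\partial_a\mathsf F)v+sa$ with $|v|+|s|\le C|y|$. Therefore $(\partial_a\mathsf F)^{-1}$ has norm at most $CN^\epsilon$. Since $\mathsf M=N\tau^{n-2}\partial_a\mathsf F$, the $\ell^\infty$ bound follows from \eqref{E:tau}. The $\ell^1$ bound follows by duality, because $a_i^{n-2}\mathsf M_{ij}$ is symmetric.
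\end{proof}

Let one point $p_i$ move with unit speed. Differentiating \eqref{E:match} and using $(iii)$ gives
\begin{equation}\label{E:taudot}
\sum_j|\dot\tau_j|\le Cw_i,\qquad|\dot\tau|\le\frac{Cw_i}N,\qquad\text{where }w_i:=\sum_{j\ne i}\Big(\frac\tau{d_{ij}}\Big)^{n-1}.
\end{equation}

\subsection{Moving a point out of a crowded ball}

Since $\mu_0$ has bounded density, we can select points from a fine net to obtain, for all large $N$, configurations $\bar\bp^N$ with $\mu_{\bar\bp^N}\to\mu_0$ and mutual distances at least $cN^{-1/n}$. Fix $b_0$ so large that these are $b_0$-spread and that $\mu_0(B)\le\frac14b_0s^\sigma$ for every closed ball $B$ of radius $s$.

Given $\bp$, call a closed ball $B$ of radius $s$ \emph{crowded} if it contains at least two of the points and $\mu_\bp(B)\ge\frac12b_0s^\sigma$. If there is no crowded ball, all the inequalities in the definition of $b_0$-spread are strict.

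Given $i$, use normal coordinates on a ball $D$ of fixed small radius centered at $p_i$. Let $\bp(y)$ be the configuration in which $p_i$ is replaced by $y$. Put
\[
\mu'=\mu_\bp-\tfrac1N\delta_{p_i},\qquad\Phi(y)=\int_D\Gamma(|y-x|)\,d\mu'(x),\qquad\Psi(y)=\int_Sd(y,x)^{1-n}d\mu'(x).
\]
The next lemma uses the subharmonicity of $\Phi$, as do the classical separation estimates for Fekete points \cite{Dahlberg}.

\begin{lemma}\label{L:move}
There are $K,b_1,c,r_0>0$, depending only on $S$ and $b_0$, with the following property. Suppose that $\bp$ is $b_0$-spread and has a crowded ball, and that the largest radius $r$ of a crowded ball is at most $r_0$. Then there are $i$ and $y$, with $|y|\le Kr$, such that:
\begin{enumerate}
\item $\bp(y)$ is $b_0$-spread, and $\bp(y')$ is $b_1$-spread for all $y'$ in the segment $[0,y]$;
\item $\Phi(y)-\Phi(0)\ge c\sqrt r$, \ $\int_{[0,y]}\Psi\le K^2\sqrt r$, \ and $\Psi\ge c/\sqrt r$ on $[0,y]$.
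\end{enumerate}
\end{lemma}

\begin{proof}
Until $K$ is fixed, constants are independent of $K$, and $r_0$ is small depending on $K$. A ball containing two points is crowded as long as $\frac12b_0s^\sigma\le2/N$, so $\frac12b_0r^\sigma\ge2/N$. Hence
\begin{equation}\label{E:maximal}
\mu_\bp(B_s)<\tfrac12b_0s^\sigma\quad\text{for every ball of radius }s>r .
\end{equation}
Choose $p_i$ in a crowded ball of radius $r$. Then
\begin{equation}\label{E:mass}
\mu'(B_{2r}(p_i))\ge\tfrac14b_0r^\sigma,\qquad\mu'(B_s(p_i))\le Cs^\sigma\quad\text{for all }s .
\end{equation}
Let $B=B_{Kr}(p_i)$. If $s=d(x,p_i)$, then both $\Gamma(s+Kr)-\Gamma(s)$ and $\int_Bd(y,x)^{1-n}|y|^{1-n}dy$ are at most $Cs^{2-n}\min\{(Kr/s)^{1/4},Kr/s\}$. Integrating in $x$ with \eqref{E:mass} gives
\begin{equation}\label{E:upper}
\sup_B\Phi-\Phi(0)\le C\sqrt{Kr},\qquad\int_B\Psi(y)|y|^{1-n}dy\le C\sqrt{Kr}.
\end{equation}

We discard three subsets of $B$.

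(a) \emph{The $y$ for which $\bp(y)$ is not $b_0$-spread.} For such $y$, some $k\ge2$ points including $y$ have diameter less than $s_y=(k/(b_0N))^{1/\sigma}$. So $\mu'(B_{s_y}(y))\ge(k-1)/N\geq\frac12b_0s_y^\sigma$, and $s_y\le r$ by \eqref{E:maximal}. By the Vitali covering lemma, these $y$ have measure at most $Cr^{n-\sigma}\mu'(B_{2Kr}(p_i))\le CK^{-3/2}|B|$.

(b) \emph{The $y$ for which $[0,y]$ passes within $\ell/K$ of another point $p_j$}, where $\ell=(2/(b_0N))^{1/\sigma}$. Since $d_{ij}\ge\ell$, \eqref{E:mass} gives $\Psi(0)\le C\ell^{-1/2}$. So the proportion of these $y$ is at most $C\sum_{j\ne i}(\ell/(Kd_{ij}))^{n-1}\le CK^{1-n}N\ell^\sigma\le C/K$.

(c) \emph{The $y$ with $\int_{[0,y]}\Psi>K^2\sqrt r$.} By \eqref{E:upper} and polar coordinates, their proportion is at most $CK^{-3/2}$.

For each $x$, the mean of $\Gamma(|y-x|)-\Gamma(|x|)$ over $y\in B$ is nonnegative by subharmonicity. It is at least $cr^{2-n}$ if $|x|\le2r$ and $K$ is large. By \eqref{E:mass}, the mean of $\Phi-\Phi(0)$ over $B$ is therefore at least $c\sqrt r$. By \eqref{E:upper}, the discarded points contribute at most $CK^{-1/2}\sqrt r$ to this mean. For a large fixed $K$, some remaining $y$ thus has $\Phi(y)-\Phi(0)\ge\frac c2\sqrt r$.

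Along $[0,y]$ all mutual distances are at least $\ell/(2K)$, and only one point moves. So $b_1=2(2K)^\sigma b_0$ works. The lower bound for $\Psi$ follows from \eqref{E:mass}, after decreasing $c$.
\end{proof}

\section{Doubling an unstable hypersurface}\label{S:doubling}

We apply Lemma \ref{L:sizes} with $b=2b_1$, which fixes $\delta$ and $\Omega_N$. The symbol $o(\cdot)$ refers to $N\to\infty$, uniformly in $\bp\in\Omega_N$.

\begin{proposition}\label{P:reduction}
For large $N$ there is a smooth family $\{\Si_\bp\}_{\bp\in\Omega_N}$ of connected, $2$-sided, embedded doublings of $S$ with necks at the points $p_i$. As $N\to\infty$, $[\Si_\bp]\to2[S]$, and the $i$-th neck rescaled by $1/\tau_i$ converges in $C^2_{\rm loc}$ to $\cK_1$, uniformly in $i$ and $\bp$. The area $\cA(\bp)=\|\Si_\bp\|$ has the following properties.
\begin{enumerate}
\item $\cA(\bp)=2\|S\|-(e_n+o(1))N\tau^n$, where $e_n>0$ depends only on $n$.
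\item $\nabla_{p_i}\cA=2\kappa\sum_{j\ne i}(\tau_i\tau_j)^{n-1}\nabla_xG(p_i,p_j)+o(\tau^{n-1}w_i)$.
\item If $\bp$ is a critical point of $\cA$, then $\Si_\bp$ is minimal.
\end{enumerate}
\end{proposition}

The proof occupies Sections \ref{SS:approx}--\ref{SS:force}. \emph{In these subsections we use the rescaled metric $\tau^{-2}g$}, with its own $d$, $V$, $J$ and $G$. The waists become $a_i$. The equations \eqref{E:match} keep their form, $\mathsf M$ is unchanged, and the right side of \eqref{E:green} gains a factor $\tau$. We write $X\lesssim Y$ if $X\le C|\log\tau|^CY$. By \eqref{E:tau}, $c\le N\tau^{n-2}\lesssim1$ in all dimensions.

\subsection{The approximate solution}\label{SS:approx}

Let $R=\tau^{-1/(40n^2)}$. Since $d_{ij}\gtrsim\tau^{-1/(2n-3)}$, we have $d_{ij}\ge R^{20n}$ for large $N$. Also $\tau\le R^{-20n}$. Put $r_i=d(\cdot,p_i)$ and $W_s=\sum_ir_i^{-s}$. On the set where $r_i\geq a_i$ for all $i$, \eqref{E:dyadic}, Cauchy--Schwarz and $r_i\le C/\tau$ give
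\begin{equation}\label{E:weights}
\begin{gathered}
W_{n-2}\lesssim1,\qquad W_{n-1}^2\lesssim W_n,\qquad W_n^2\lesssim W_{n+2},\\
\tau^2\lesssim\tau W_{n-1}\lesssim W_n\lesssim\tau^{-1/2}W_{n+1/2}.
\end{gathered}
\end{equation}
Where $r_i\le4R$ we also have
\begin{equation}\label{E:others}
\sum_{j\ne i}r_j^{-s}\lesssim R^{-20n}\qquad(s\ge n-1).
\end{equation}
In particular $W_s\le2r_i^{-s}$ there for $n-1\le s\le n+2$.

Fix a cutoff $\chi$ which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$, and let $\chi_i=\chi(r_i/R)$. With $U=\sum a_j^{n-1}G(\cdot,p_j)$, define
\[
u=\sum\chi_ik_{a_i}(r_i)+\Big(1-\sum\chi_i\Big)U .
\]
By \eqref{E:green}, \eqref{E:cat}, \eqref{E:match} and \eqref{E:others},
\begin{equation}\label{E:fit}
|\nabla^k(U-k_{a_i}(r_i))|\lesssim R^{-n-k}\qquad\text{for }R\le r_i\le4R,\ k\le4 .
\end{equation}
Let $\Si_0$ be the graph $z=u$ over the part of $\hat S$ where $r_i\ge a_i$ for all $i$. In the chart given by normal coordinates at $p_i$ and the signed distance $z$, it coincides with $\cK_{a_i}$ for $r_i\le R$. So it is a smooth closed hypersurface. We call $\{r_i\le2a_i\}$ the $i$-th \emph{core}. Off the cores,
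\begin{equation}\label{E:ubounds}
c\le u\lesssim1,\qquad|\nabla u|\le CW_{n-1}\le C,\qquad|\nabla^2u|+|\nabla^3u|\le CW_n .
\end{equation}
Only the lower bound needs an argument. By \eqref{E:fit} it suffices to bound $U$ where the nearest point $p_i$ has $r_i\ge R$. If $n\ge3$, Lemma \ref{L:sizes}$(ii)$ gives $U\ge c-CR^{2-n}$. If $n=2$ and $\tau r_i\ge N^{-4}$, it gives $U\ge cN-C\log N$. If $n=2$ and $\tau r_i\le N^{-4}$, then \eqref{E:match} and $\tau d_{ij}\ge cN^{-2}$ give $U=a_i\log(2r_i/a_i)+O(1/N)$.

Appendix \ref{A:catenoid} equips each $\cK_{a_i}$ with a transversal vector field $\xi$, a measure $dm$, and an $\R^n$-valued function $\zeta_i$ supported in the core. Extend $\xi$ to $\Si_0$ as the gradient of the distance to $S$. Extend $dm$ as the measure of $\hat S$ where all $r_i\ge3a_i$, interpolating with a cutoff on $2a_i\le r_i\le3a_i$. For a small function $\phi$ on $\Si_0$, let $\Si(\phi)=\{y+\phi(y)\xi(y)\}$ in Fermi coordinates. Define $\cH$ and $L$ by
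\[
\frac d{ds}\Big|_{s=0}\|\Si(\phi+s\psi)\|=\int_{\Si_0}\cH(\phi)\psi\,dm,\qquad L=D\cH(0).
\]
Let $|f|_\alpha(y)$ be the $C^{0,\alpha}$ norm of $f$ on the unit ball about $y$, with $\alpha=1/4$. We measure derivatives with the metric of the catenoid on the cores and that of $\hat S$ away from them. Put
\[
\|\phi\|_*=\sup\Big(|\phi|+\frac{|\nabla\phi|}{W_{n-1}}+\frac{|\nabla^2\phi|_\alpha}{W_n}\Big),\qquad\|f\|_{**}=\sup\frac{|f|_\alpha}{W_{n+1/2}}.
\]

\begin{lemma}\label{L:error}
We have $\|\cH(0)\|_{**}\lesssim R^{-3/2}$. If $\|\phi\|_*\le R^{-1}$, then $\|D^2\cH(\phi)(\psi,\psi')\|_{**}\lesssim\|\psi\|_*\|\psi'\|_*$. Moreover, as operators from $\|\cdot\|_*$ to $\|\cdot\|_{**}$:
\begin{enumerate}
\item $L-J$ has norm $\lesssim1$ where all $r_i\ge3a_i$, and norm $\lesssim R^{-3/2}$ where all $r_i\ge R$;
\item $L-L_0$ has norm $\lesssim R^{-3/2}$ on $\{r_i\le4R\}$, where $L_0$ is the operator of the Euclidean catenoid $\cK_{a_i}$.
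\end{enumerate}
\end{lemma}

\begin{proof}
Where all $r_i\ge3a_i$, $\cH(\phi)$ is the Euler--Lagrange operator of the integrand $\theta\sqrt{1+|dv|^2_{g_v}}$ at $v=u+\phi$. Expanding it with \eqref{E:theta} and rescaling gives
\[
\cH(\phi)=Jv+\nabla v*\nabla v*\nabla^2v+\tau\,v*\nabla^2v+\tau\,\nabla v*\nabla v+\tau^2v*\nabla v+\tau^3v*v .
\]
Each product is a multilinear expression whose coefficients are fixed smooth functions of the base point in the original scale, of $\tau v$, and of $\nabla v$. By \eqref{E:weights} and \eqref{E:ubounds}, the nonlinear terms have local H\"older norm $\lesssim W_{n+2}+\tau W_n$. So do their first two derivatives in directions of unit $\|\cdot\|_*$-norm. This quantity is $\lesssim W_{n+1/2}$ everywhere, and it is $\lesssim R^{-3/2}W_{n+1/2}$ where all $r_i\ge R$. On that set $Ju=J(u-U)$, which is $\lesssim R^{-3/2}W_{n+1/2}$ by \eqref{E:fit}.

Near $\Si_0\cap\{r_i\le4R\}$, the ambient metric and its derivatives differ from the Euclidean ones by $\lesssim\tau\le R^{-20n}$. The hypersurface is a Euclidean catenoid for $r_i\le R$. For $R\le r_i\le4R$, both $L$ and $L_0$ differ from the Euclidean $-\Delta$ by terms estimated as above. On $\{r_i\le3a_i\}$ the weights are comparable to $1$ and the geometry is bounded. All the claims follow.
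\end{proof}

\subsection{Solving modulo translations of the necks}

Let $\mathcal X$ be the space of pairs $(\phi,\mathbf c)\in C^{2,\alpha}(\Si_0)\times(\R^n)^N$ with $\int\phi\,\zeta_i\,dm=0$ for all $i$. Its norm is $\|\phi\|_*+\max|c_i|$.

\begin{lemma}\label{L:linear}
The map $(\phi,\mathbf c)\mapsto L\phi-\sum c_i\cdot\zeta_i$ is an isomorphism from $\mathcal X$ onto $(C^{0,\alpha}(\Si_0),\|\cdot\|_{**})$. Its inverse has norm $\lesssim R^{1/8}$.
\end{lemma}

\begin{proof}
The map is Fredholm of index zero. So it suffices to solve the equation, for $\|f\|_{**}\le1$, with a solution of norm $\lesssim R^{1/8}$ and an error of norm $o(1)$. Iteration then gives an exact solution. Write $f_i=\chi(r_i/R^{1/4})f$ and $f_0=f-\sum_{i\geq1}f_i$.

\emph{The part away from the necks.} Extended by zero, $f_0$ is a function on $\hat S$ with $|f_0|_\alpha\lesssim R^{-1/16}\sum(1+r_i)^{-n-1/4}$. We have $|\nabla_x^k\hat G(x,y)|\lesssim d(x,y)^{2-n-k}$. Splitting the integral at $d(x,y)=r_i(x)/2$ gives
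\[
\int_{d(x,y)\ge1}d(x,y)^{2-n-k}(1+r_i(y))^{-n-1/4}dy\lesssim(1+r_i(x))^{2-n-k}\qquad(k=0,1,2).
\]
The part of $f_0$ at bounded distance from $x$ is handled by Schauder estimates. It follows that $\phi_0=\big(1-\sum\chi(r_i/3a_i)\big)J^{-1}f_0$ has $\|\phi_0\|_*\lesssim R^{-1/16}$. By Lemma \ref{L:error}$(i)$, also $\|L\phi_0-f_0\|_{**}\lesssim R^{-1/16}$.

\emph{The part near the necks.} Regard $f_i$ as a function on $\cK_{a_i}$. It is supported in $\{r\le2R^{1/4}\}$, so its norm in the space $C^{0,\alpha}_{-n-3/4}$ of the appendix is $\lesssim(R^{1/4})^{1/4+\alpha}=R^{1/8}$. Lemma \ref{L:catenoid} gives $\phi_i$ and $c_i$ with $L_0\phi_i=f_i+c_i\cdot\zeta_i$ and $\int\phi_i\zeta_i\,dm=0$. On the two ends,
\[
\phi_i=b_i^\pm+q_i^\pm\Gamma+\phi_i',\qquad|c_i|+|b_i^\pm|+|q_i^\pm|+\|\phi_i'\|_{C^{2,\alpha}_{5/4-n}}\lesssim R^{1/8}.
\]
Let $p_i^\pm\in\hat S$ be the corresponding lifts of $p_i$. For numbers $s_i,s_i'$ to be chosen, and the Jacobi fields $Z_0,Z_1$ of \eqref{E:fields}, set
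\[
\tilde\phi_i=\phi_i+s_iZ_1+s_i'Z_0,\qquad\psi=\sum_{j,\pm}q_j^\pm\hat G(\cdot,p_j^\pm)+(n-1)\sum_js_ja_j^{n-2}G(\cdot,p_j).
\]
Near $p_i^\pm$, the functions $\tilde\phi_i$ and $\psi$ have the same coefficient of $\Gamma$. Let $B_i^\pm$ be the value at $p_i^\pm$ of the first sum in $\psi$, with our convention on the diagonal. By \eqref{E:dyadic}, $|B_i^\pm|\lesssim R^{1/8}$. The constant terms of $\tilde\phi_i$ and $\psi$ agree if
\[
(\mathsf Ms)_i\pm s_i'=B_i^\pm-b_i^\pm .
\]
By Lemma \ref{L:sizes}$(iii)$, this system has a solution with $|s_i|+|s_i'|\lesssim R^{1/8}$. Then \eqref{E:green} and \eqref{E:others} show that on $R\le r_i\le4R$ the difference $\psi-\tilde\phi_i$ has scale-invariant $C^{2,\alpha}$ norm $\lesssim R^{1/8}R^{5/4-n}$.

Finally put $\phi=\phi_0+\sum\chi_i\tilde\phi_i+(1-\sum\chi_i)\psi$. Then $(\phi,\mathbf c)$ lies in $\mathcal X$ and has norm $\lesssim R^{1/8}$. The cutoffs $\chi_i$ produce an error $\lesssim R^{1/8-n-3/4}\lesssim R^{-1/8}W_{n+1/2}$. By Lemma \ref{L:error}, replacing $L_0$ and $J$ by $L$ produces an error of norm $\lesssim R^{1/8-3/2}$. Hence $\|L\phi-\sum c_i\cdot\zeta_i-f\|_{**}\lesssim R^{-1/16}$.
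\end{proof}

By Lemmas \ref{L:error} and \ref{L:linear} and the contraction principle, the ball of radius $R^{-1}$ in $\mathcal X$ contains exactly one solution of
\begin{equation}\label{E:reduced}
\cH(\phi)=\sum c_i\cdot\zeta_i ,
\end{equation}
and its norm is $\lesssim R^{-11/8}$. It is smooth by elliptic regularity. The linearization at this solution is invertible, so by uniqueness and the implicit function theorem it depends smoothly on $\bp$. We define $\Si=\Si_\bp=\Si(\phi)$.

This hypersurface is $C^2$-close to a catenoid near each core, and elsewhere it is the graph of $v=u+\phi>0$. So it is embedded, connected and $2$-sided. Its angle with the level sets of $z$ satisfies $\vartheta\le CW_{n-1}$. Since $\int W_n\lesssim N$ and $N\lesssim\tau^2\|S\|$, the mean of $\vartheta^2$ tends to $0$. This gives $[\Si_\bp]\to2[S]$ in the original metric.

For an ambient vector field $Y$, let $Y^\xi$ be the function for which $Y-Y^\xi\xi$ is tangent to $\Si$. By \eqref{E:reduced}, the first variation of $\Si$ is
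\begin{equation}\label{E:firstvar}
\delta\Si(Y)=\sum_jc_j\cdot\int\zeta_jY^\xi\,dm .
\end{equation}

\subsection{The area}

We prove Proposition \ref{P:reduction}$(i)$. The projection $\Si\to S$ has Jacobian $\cos\vartheta/\theta$. By the rescaled forms of \eqref{E:theta} and \eqref{E:traces},
\[
1-\frac{\cos\vartheta}\theta-\frac12\Div_\Si(z\nabla z)=\frac12(1-\cos\vartheta)^2+\mathcal E,\qquad|\mathcal E|\lesssim\tau^3+\tau\vartheta^2\lesssim\tau W_n .
\]
Here the terms $\frac12Vz^2$ have cancelled. We integrate over $\Si$. The term $\mathcal E$ contributes $o(N)$, and so does the divergence by \eqref{E:firstvar}. The projection is two-to-one off the cores, and the cores are close to catenoids. So the Jacobian integrates to $2\|S\|-2|B^n|\sum a_i^n+o(N)$, where $B^n$ is the unit ball.

The function $(1-\cos\vartheta)^2$ is at most $Cr_i^{4-4n}$ on $\{r_i\le R\}$. Elsewhere it is $\lesssim W_{n+2}$, with integral $\lesssim NR^{-2}$. Since $\sum a_i^n=N$, dominated convergence gives
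\[
\|\Si\|=2\|S\|-e_nN+o(N),\qquad e_n=2|B^n|-\frac12\int_{\cK_1}(1-\cos\vartheta)^2 .
\]
On $\cK_1$ we have $\sin\vartheta=r^{1-n}$. Therefore
\[
\frac12\int_{\cK_1}(1-\cos\vartheta)^2=\frac{n|B^n|}{n-1}\int_0^{\pi/2}\frac{(1-\cos\vartheta)^2}{(\sin\vartheta)^{2+\frac1{n-1}}}d\vartheta\le2|B^n|\int_0^{\pi/2}\frac{\sin\vartheta\,d\vartheta}{(1+\cos\vartheta)^2}=|B^n|.
\]
So $e_n>0$, and scaling back proves $(i)$.

\subsection{The force on a neck}\label{SS:force}

We prove Proposition \ref{P:reduction}$(ii)$ and $(iii)$. Fix $i$ and work in the chart at $p_i$, with $r=r_i$. Write
\[
w=w_i=\sum_{j\ne i}d_{ij}^{1-n},\qquad E=\sum_{j\ne i}a_j^{n-1}\nabla_xG(p_i,p_j),
\]
so that $|E|\le Cw$. We first show by a flux computation that
\begin{equation}\label{E:ci}
c_i=2\kappa a_i^{n-1}E+o(w).
\end{equation}

We have $w\ge cN\tau^{n-1}\ge c\tau$ and $w\lesssim R^{-20n}$. Define $\rho$ by $\rho^{1-n}=R^{1/2}w$. Then
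\begin{equation}\label{E:rho}
\rho\ge R^{10},\qquad\rho=o\big(\min_{j\neq i}d_{ij}\big),\qquad\tau\rho\le\tau\rho^{n-1}\le CR^{-1/2},\qquad\tau\rho^{2-n}=o(w).
\end{equation}
For the last relation when $n=2$, use $w\ge cN\tau$. On each sheet $|Dv|\le Cr^{1-n}$ for $3a_i\leq r\le2\rho$. On the annulus $\rho\le r\le2\rho$ we have $|D\phi|\le CR^{-1}\rho^{1-n}=o(w)$. So \eqref{E:green} and \eqref{E:rho} give
\begin{equation}\label{E:Dv}
Dv=a_i^{n-1}r^{-n}x+E+o(w)\qquad(\rho\le r\le2\rho).
\end{equation}

Let $e\in\R^n$ be a unit vector and let $X=\chi(r/\rho)e$. In our chart,
\[
g_z-\mathrm{Id}=O(\tau^2r^2+\tau|z|),\qquad\partial_xg_z=O(\tau^2(r+|z|)).
\]
So the part $\{r\le3a_i\}$ contributes $O(\tau^2)$ to $\delta\Si(X)$. Write the area of a sheet as $\int F(x,v,Dv)\,dx$. Each sheet contributes
\[
\int_{r\ge3a_i}\big(F\Div X+F_x\cdot X-F_{\eta_k}\,\partial_kX^l\,\partial_lv\big)dx .
\]
Write $F(x,z,\eta)=F_0(x)+\frac12|\eta|^2+F_1(x,z,\eta)$ with $F_0=\sqrt{\det g_0}$. The contribution of $F_0$ is $-\int_{r\le3a_i}e\cdot DF_0=O(\tau^2)$. For bounded $\eta$ and $|z|\lesssim1$, \eqref{E:theta} gives
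\[
|F_1|+|\eta||\partial_\eta F_1|\lesssim|\eta|^4+(\tau^2r^2+\tau)|\eta|^2+\tau^2,\qquad|\partial_xF_1|\lesssim\tau^2r|\eta|^2+\tau^3 .
\]
Since $DX$ is supported in the annulus, \eqref{E:rho} shows that the contribution of $F_1$ is
\[
\lesssim\rho^{1-n}\big(\rho^{2-2n}+\tau^2\rho^2+\tau\big)+\tau^2\rho^{n-1}\lesssim R^{-1/2}w .
\]
It remains to insert \eqref{E:Dv} in $\int\big(\frac12|Dv|^2\Div X-\partial_kX^l\,\partial_kv\,\partial_lv\big)dx$. The terms quadratic in $r^{-n}x$ and those quadratic in $E$ are odd in $x$, so they integrate to zero. The error term in \eqref{E:Dv} contributes $o(w)$. The cross terms sum to
\[
-a_i^{n-1}(E\cdot e)\int r^{1-n}\partial_r\big(\chi(r/\rho)\big)dx=\kappa a_i^{n-1}E\cdot e .
\]
Adding the two sheets gives $\delta\Si(X)=2\kappa a_i^{n-1}E\cdot e+o(w)$. On the other hand, $X=e$ on the $i$-th core and $X=0$ on the others. So \eqref{E:firstvar} and the normalization of $\zeta_i$ give $\delta\Si(X)=c_i\cdot e+o(|c_i|)$. This proves \eqref{E:ci}.

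Now move $p_i$ with velocity $e$. Keep the rescaled metric fixed, and transport the frame at $p_i$ by parallel translation. In the chart at $p_j$, the $j$-th core is parametrized by $y\mapsto a_j(y+\phi^j(y)\xi(y))$, $y\in\cK_1$, where $\int\phi^j\zeta\,dm=0$ at all times. Its velocity is a sum of three terms. The term $a_j\dot\phi^j\xi$ contributes nothing to \eqref{E:firstvar}, by the constraint. The dilation term is $O(|\dot a_j|)$. If $j=i$, the motion of the chart adds $e+O(\tau)$. By \eqref{E:taudot},
\begin{equation}\label{E:gradA}
\nabla_{p_i}\cA=c_i+o(|c_i|)+O\big(w_i\max_j|c_j|\big).
\end{equation}
Together with \eqref{E:ci} and $\max|c_j|\le R^{-1}$, this gives $(ii)$ after scaling back. At a critical point of $\cA$, apply \eqref{E:gradA} with $|c_i|$ maximal. Since $w_i=o(1)$, we get $\mathbf c=0$, so $\Si_\bp$ is minimal. Proposition \ref{P:reduction} is proved. \qed

\subsection{Proof of Theorem \ref{T:doubling}}

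We return to the metric $g$. Let $\mathcal P_N\subset\Omega_N$ be the compact set of $b_0$-spread configurations with $\mathbf d(\mu_\bp,\mu_0)\le\delta/2$. For large $N$ it contains $\bar\bp^N$. Let $\bp^N$ maximize $\cA$ on $\mathcal P_N$.

\medskip
\textbf{Claim 1:} \textit{$\mu_{\bp^N}\to\mu_0$.}

Proposition \ref{P:reduction}$(i)$ gives $\tau(\bp^N)\le(1+o(1))\tau(\bar\bp^N)$. By \eqref{E:tau} and Lemma \ref{L:sizes}$(i)$, it follows that $\liminf t(\bp^N)\ge t_0$. Apply Lemma \ref{L:compact} to any subsequence, with the weights $a_j^{n-1}$, and pass to the limit in \eqref{E:system}. We obtain a limit measure $\mu$, a number $t\ge t_0$, and a continuous function $u$ with
\[
\max_i|a_i-u(p_i)|\to0,\qquad tu=G(u^{n-1}\mu),\qquad\int u^nd\mu=1 .
\]
By Lemma \ref{L:sizes}$(ii)$, $u>0$. So $\mu=\mu_0$ by Lemma \ref{L:equilibrium}.

\medskip
\textbf{Claim 2:} \textit{For large $N$, $\bp^N$ has no crowded ball.}

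Suppose the contrary along a subsequence, and let $r$ be the largest radius of a crowded ball. By Claim 1 and the choice of $b_0$, $r\to0$. Take $i$ and $y$ from Lemma \ref{L:move}. The measures of the configurations $\bp^N(y')$, $y'\in[0,y]$, converge to $\mu_0$ uniformly. So these configurations lie in $\Omega_N$, and $\bp^N(y)\in\mathcal P_N$.

Along the segment $w_i=N\tau^{n-1}\Psi$, so $|\nabla\log\tau|\le C\Psi$ by \eqref{E:taudot}. Since $\int_{[0,y]}\Psi\to0$, we have $\tau=(1+o(1))\tau_*$ there, where $\tau_*=\tau(\bp^N)$.

Consider the sum in Proposition \ref{P:reduction}$(ii)$. The points at distance more than $r^{1/(4n)}$ from $p_i$ contribute at most $Cr^{-1/4}=o(\Psi)$ to $\Psi$. For the other points, $a_j=u_0(p_i)+o(1)$ by Lemma \ref{L:sizes}$(i)$, and the same holds for the moving point. For those points \eqref{E:green} also gives
\[
\partial_{y'}G(y',p_j)=\partial_{y'}\Gamma(|y'-p_j|)+o\big(d(y',p_j)^{1-n}\big).
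\]
Hence, along the segment,
\[
\partial_{y'}\cA(\bp^N(y'))=2\kappa N\big(\tau_*u_0(p_i)\big)^{2n-2}\big(\partial_{y'}\Phi+o(\Psi)\big).
\]
By Lemma \ref{L:move}$(ii)$, the last factor has integral at least $(c-o(1)K^2)\sqrt r>0$ along $[0,y]$. So $\cA(\bp^N(y))>\cA(\bp^N)$, a contradiction.

\medskip
By the two claims, $\bp^N$ is an interior point of $\mathcal P_N$, hence a critical point of $\cA$. By Proposition \ref{P:reduction}, $\Si_N=\Si_{\bp^N}$ is minimal, has area less than $2\|S\|$, and converges to $2[S]$. A fixed compact piece of $\cK_1$ is unstable. So $\Si_N$ contains $N$ disjoint unstable domains, and $\ind(\Si_N)\ge N$. \qed

\section{Generic scarring along every minimal hypersurface}\label{S:scarring}

\begin{proof}[Proof of Corollary \ref{C:unstable}]
The doublings in Theorem \ref{T:doubling} are connected, $2$-sided and unstable. They are non-degenerate because $g$ is bumpy, so the theorem applies to them again. Given $k$, let $\varepsilon$ be the minimum of $f$ on $[2^{k-1}\|S\|,2^k\|S\|]$. Double $k$ times in succession. At each step take $N\ge k$ so large that the renormalized varifold moves by less than $\varepsilon/k$ and the area is multiplied by at least $2^{1-1/k}$. The result $\Si_k$ has area in that interval and index at least $k$. After renormalization, its distance from $S$ is less than $\varepsilon\le f(\|\Si_k\|)$.
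\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
The space of pairs $(g,S)$ with $\lambda(S)>0$ is second countable in the smooth topology. By the implicit function theorem, each family $\{(g,S_g):g\in\cU\}$ from Theorem \ref{T:deform} is open in it. So countably many of these families, with domains $\cU^{(l)}$, cover it. Each set $\cU^{(l)}\setminus\cU^{(l)}_m$ is nowhere dense. Hence the bumpy metrics which lie in none of these sets form a residual set. Let $g$ be such a metric, and let $S$ be a connected minimal hypersurface. Then $\lambda(S)\ne0$.

If $\lambda(S)<0$, apply Corollary \ref{C:unstable} with $f(x)=1/x$ and discard finitely many terms.

If $\lambda(S)>0$, then $(g,S)$ belongs to one of the families, and $g\in\cU_m^{(l)}$ for all $m$. So there are minimal hypersurfaces $\Si_k$, disjoint from $S$, which satisfy \eqref{E:deform} with $m=k$. This gives $(i)$, $(iii)$ and $(iv)$. By Theorem \ref{T:constancy},
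\[
\bF\Big(\frac{[S]}{\|S\|},\frac{[\Si_k]}{\|\Si_k\|}\Big)\le\frac{C(\log\|\Si_k\|)^{3/4}}{\|\Si_k\|},
\]
which gives $(ii)$ for large $k$.

Finally we justify the statement on components in Remark \ref{R:main}. By Theorem \ref{T:constancy}$(i)$, $\Si_k$ has at most $C(\log\|\Si_k\|)^{1/4}$ components. For large $k$ its largest component $\Si_k'$ therefore has $\|\Si_k'\|\ge\|\Si_k\|^{1/2}$, and so $I(\Si_k')\le(2\log\|\Si_k'\|)^{1/4}$. The same estimate then applies to $\Si_k'$.
\end{proof}

\appendix

\section{The Jacobi operator of the catenoid}\label{A:catenoid}

The material here is standard; see for instance \cite{FP}. Write $r=|x|$. On $\cK_1$ fix a smooth transversal vector field $\xi$ and a smooth positive measure $dm$, both invariant under $O(n)\times O(1)$. We require that $\xi=\pm\partial_z$ and $dm=dx$ on the ends $\{r\ge2,\ \pm z>0\}$. Transfer them to $\cK_a$ by scaling, so that the same holds for $r\ge2a$.

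Let $L_0$ be the operator which represents, with respect to $dm$, the second variation of area for the deformations $\phi\,\xi$. It is formally self-adjoint. We have $L_0\phi=0$ exactly when $\phi\langle\xi,\nu\rangle$ is a Jacobi field. On the ends,
\begin{equation}\label{E:L0}
L_0=-\Delta+O(r^{2-2n})\nabla^2+O(r^{1-2n})\nabla .
\end{equation}
The horizontal translations by $e\in\R^n$, the vertical translation, and the change of waist give elements $Z_e,Z_0,Z_1$ of the kernel. On the ends,
\begin{equation}\label{E:fields}
Z_e=O(r^{1-n}),\qquad Z_0=\pm1,\qquad Z_1=\partial_ak_a=h'(a)+(n-1)a^{n-2}\Gamma+O(r^{-n}).
\end{equation}
On $\cK_1$ fix $\zeta=\eta(r)x$, supported in $\{r<2\}$, with $\int\zeta Z_e\,dm=e$ for all $e$. On $\cK_a$ use $a^{-n}\zeta(\cdot/a)$, which has the same normalization. By symmetry, $\zeta$ is orthogonal to $Z_0$ and $Z_1$.

Let $C^{k,\alpha}_\gamma$ be the usual weighted H\"older space of functions which are $O(r^\gamma)$, with scale-invariant norms on dyadic annuli.

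\begin{lemma}\label{L:catenoid}
Let $a$ range over a compact subset of $(0,\infty)$. For $f\in C^{0,\alpha}_{-n-3/4}(\cK_a)$ there are $\phi$ and $c\in\R^n$ with $L_0\phi=f+c\cdot\zeta$ and $\int\phi\,\zeta\,dm=0$. On the ends $\phi=b^\pm+q^\pm\Gamma+\phi'$, and
\[
|c|+|b^\pm|+|q^\pm|+\|\phi\|_{C^{2,\alpha}_{1/2}}+\|\phi'\|_{C^{2,\alpha}_{5/4-n}}\le C\|f\|_{C^{0,\alpha}_{-n-3/4}} .
\]
\end{lemma}

\begin{proof}
We use the Fredholm theory of elliptic operators asymptotic to the Euclidean Laplacian \cite{LM}, in its H\"older form. For $\gamma\notin\mathbb Z$, the map $L_0:C^{2,\alpha}_\gamma\to C^{0,\alpha}_{\gamma-2}$ is Fredholm, and its range is the annihilator of $\ker L_0\cap C^{2,\alpha}_{2-n-\gamma}$. We take $\gamma=1/2$.

To find the decaying Jacobi fields, decompose in spherical harmonics of degree $l$. For $l=0$ the solutions are spanned by $Z_0$ and $Z_1$, and no nonzero combination decays on both ends. For $l\ge1$ a decaying radial part is $O(r^{2-n-l})$. For $l=1$ the translations give the positive radial part $r^{1-n}$, and the Wronskian shows that any decaying solution is a multiple of it. For $l\ge2$ the quotient by $r^{1-n}$ tends to zero on both ends, so it vanishes by the maximum principle. Thus the cokernel is spanned by the $Z_e$.

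Choose $c$ so that $f+c\cdot\zeta$ is orthogonal to all $Z_e$. Solve for $\phi\in C^{2,\alpha}_{1/2}$, and subtract some $Z_e$ to get $\int\phi\,\zeta\,dm=0$. By \eqref{E:L0} and $2n-\frac12\ge n+\frac34$, we have $\Delta\phi\in C^{0,\alpha}_{-n-3/4}$ on each end. So on each end $\phi$ is the sum of a function in $C^{2,\alpha}_{5/4-n}$ and a harmonic function which is $O(r^{1/2})$. The latter equals $b^\pm+q^\pm\Gamma+O(r^{1-n})$. Each step is bounded in terms of $f$.
\end{proof}

\end{document}
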